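# A power-law rate of convergence to SLE₆ for critical bond percolation on the square lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the exploration path of critical bond percolation on $\mathbb Z^2$ can be coupled with SLE$_6$ so that, outside an event of polynomially small probability, the two curves are within a power of the mesh. Cardy's formula then holds with a power-law error. The starting point is the recent theorem that the path converges, which is qualitative. We show that this convergence improves itself. Used at one fixed ratio of scales, it forces power-law decay of the Cauchy–Riemann relation that the parafermionic observable lacks. This gives a martingale observable with an error term, and then rates for the driving term and the path.

## 1. Introduction, motivation and results

### 1.1. Introduction

Schramm [Sc, Problem 3.1] asked how fast lattice curves converge to the Schramm–Loewner evolution. A power-law rate makes SLE available on mesoscopic scales, and so gives access to sharp lattice estimates.

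For loop-erased random walk, Beneš, Johansson Viklund and Kozdron [BJK] found a rate for the driving term. Johansson Viklund [JV] showed how to pass from the driving term to the path. For site percolation on the triangular lattice, rates in Cardy's formula are due to Mendelson, Nachmias and Watson [MNW] and to Binder, Chayes and Lei [BCL]. Binder and Richards [BR] obtained a rate for that exploration path, within a framework that covers several models. Du, Gao, Li and Zhuang [DGLZ] used it to prove sharp asymptotics for arm probabilities.

Each of these results starts from an observable that is discrete harmonic or holomorphic, exactly or up to an explicit error. No such observable is known for bond percolation on $\mathbb Z^2$, whose parafermionic observable satisfies only half of the Cauchy–Riemann equations. Convergence for this model was obtained only in 2026.

**Theorem A** (OpenAI [O1, O2], case $q=1$). *In a bounded Jordan domain with marked boundary points, under uniform approximation of the marked boundary, the Dobrushin interface of critical bond percolation on $\delta\mathbb Z^2$ converges in law to chordal SLE$_6$, and crossing probabilities converge to Cardy's formula.*

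This statement carries no rate, and we know of no earlier rate for the model. We show that Theorem A implies a power-law rate. We use its statement and nothing from its proof. It is our only input from the preprints [O1, O2], so the results below may also be read as implications.

### 1.2. Overview, results and related work

Let $D$ be a bounded Jordan polygon with horizontal and vertical sides and vertices in $\mathbb Z^2$. Let $a\ne b$ be points of $\partial D\cap\mathbb Z^2$, and let $\delta=1/n$. Write $\gamma^\delta$ for the percolation interface from $a$ to $b$ in $D\cap\delta\mathbb Z^2$, and $\gamma$ for chordal SLE$_6$ in $(D,a,b)$. Let $\mathbf d$ be the supremum distance between curves, minimized over increasing reparameterizations.

**Theorem 1.1.** *There is an absolute constant $u>0$ such that, for every $(D,a,b)$ and all sufficiently small $\delta$, the two curves can be coupled with*
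$$\mathbb P\{\mathbf d(\gamma^\delta,\gamma)>\delta^u\}<\delta^u .$$

**Corollary 1.2.** *There is $u'>0$ such that, for all positive integers $k,l$, the probability of an open left–right crossing of $[0,kn]\times[0,ln]\cap\mathbb Z^2$ differs from Cardy's value by $O(n^{-u'})$.*

The exponents are small and we do not optimize them. The threshold for $\delta$ is not effective, because it comes from a compactness argument.

We now sketch the proof. Let $\Theta(e)$ be the continuously determined direction of the interface when it uses the medial edge $e$. The complex flow
$$J(e)=\mathbb E\big[e^{2i\Theta(e)/3}\mathbf 1_{e\in\gamma^\delta}\big]$$
is exactly divergence free in the interior. Pair it with a holomorphic function $\psi$ and sum by parts. This equates a boundary sum, of order $\delta^{-2/3}$, with the bulk sum $\delta\sum_x\psi'(x)G(x)$, where
$$G(x)=\sum_{e\text{ around }x}\mathbb E\big[e^{5i\Theta(e)/3}\mathbf 1_{e\in\gamma^\delta}\big]. \tag{1.1}$$
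The bulk sum is negligible if $|G|\ll\delta^{1/3}$. Discarding the phases gives only about $\delta^{1/4}$.

Our main estimate, Theorem 3.1, is that $|G|\le C\delta^{7/20}$ away from the boundary. We consider the supremum $M(r)$ of the conditional values of $G$, given everything beyond $r$ lattice steps. A quarter turn of the lattice multiplies $G$ by $e^{5\pi i/6}$. When the interface is explored from both ends, Theorem A shows that the picture near $x$ acquires a Gaussian rotation, so the phases cancel. This gives a recursive inequality for $M$ at a fixed ratio of scales, which we iterate.

Section 2 collects preliminaries and Section 3 proves the bound on $G$. Section 4 uses it to compute, with an error term, the probability that the interface visits a boundary point. Section 5 treats the driving term and then the path, following [JV].

The flow $J$ is the parafermionic observable of Smirnov [Sm] and of Riva and Cardy [RC]. Summing its local relation to get information on the boundary goes back to Duminil-Copin and Smirnov [DS]. Beffara [Be] studied the analogous defect in Smirnov's proof of Cardy's formula on general lattices. We use the faces of Garban, Pete and Schramm [GPS]. The relation between simultaneous radial growth and Dyson Brownian motion is from [Ca, HL]. Turning compactness into a rate by iterating across scales is familiar from homogenization [AL].

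## 2. Preliminaries and the parafermionic flow

### 2.1. Preliminaries

Medial edges are oriented counterclockwise around primal vertices. Interfaces follow them, with open edges on the left and dual-open edges on the right. We round their corners, so that they are simple curves.

A *Dobrushin domain* $\Omega$ is bounded by a primal path (the wired arc), a dual path (the free arc), and two short segments crossing medial edges $e_a$ and $e_b$. Boundary points are understood as prime ends. In a polygon, the wired arc runs along the boundary and the free arc runs at distance $\delta/2$ inside it. In lattice arguments $\gamma$ denotes the interface from $e_a$ to $e_b$, with law $\mathbb P_\Omega$. Given an initial or a final segment of $\gamma$, the rest is the interface of a smaller Dobrushin domain.

A *strand* of an annulus is a piece of any interface that joins its two boundary circles. Constants $c,C>0$ may change from line to line. Those appearing as exponents are absolute, and the others may depend on $(D,a,b)$.

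We use the following standard consequences of the Russo–Seymour–Welsh (RSW) theory. Let $\delta\le r\le R$.

**(R1)** An open or dual path crosses a given annulus of radii $r,R$ with probability at most $C(r/R)^c$.

**(R2)** Such an annulus has at least four strands with probability at most $Cr/R$, and at least six with probability at most $C(r/R)^{2+c}$. A half-annulus has three alternating arms with probability at most $C(r/R)^2$. See [No, BN].

**(R3)** Let $\varphi$ map a lattice domain conformally onto $\mathbb H$, and let $\lambda<\Lambda$. Suppose that every edge meeting $\varphi^{-1}(B(0,\Lambda))$ has an image of diameter at most $\lambda$. Then an open or dual path of interior edges crosses $\varphi^{-1}\{\lambda<|w|<\Lambda\}$ with probability at most $C(\lambda/\Lambda)^c$. See the proof of [KS, Proposition 2.6].

Let $p_\delta(r)$ be the probability that a boundary vertex of a half-plane is connected to distance $r$, and put $p_\delta=p_\delta(1)$. By RSW, $p_\delta(r)\le Cr^{-C}p_\delta$ for $r\le1$. Cardy's formula and quasi-multiplicativity give, as in [SW],
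$$p_\delta=\delta^{1/3+o(1)}. \tag{2.1}$$
A sharper estimate is in [Zh].

**Lemma 2.1.** *Let an interface $\sigma$ be explored from a boundary point of a simply connected lattice domain. Suppose that the boundary consists of a wired arc and a free arc adjacent to the starting point, possibly degenerate, and a third arc $\Gamma$. Let $\tau$ be a stopping time, before $\sigma$ touches $\Gamma$, at which the tip can be joined to $\Gamma$ in the slit domain by a path of diameter at most $\varepsilon$, where $\varepsilon\ge\delta$. Given $\sigma[0,\tau]$, the probability that $\sigma$ moves a distance $d$ before touching $\Gamma$ is at most $C(\varepsilon/d)^c$.*

*Proof.* The short path cuts the slit domain in two. Apart from this path and $\Gamma$, one part has only open boundary and the other only dual boundary. Suppose that $\sigma$ reaches distance $d$ without touching $\Gamma$, and consider its piece since the last visit to the short path.

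If this piece lies in the first part, the dual edges on its right were unrevealed at time $\tau$. They cross an annulus of radii $C\varepsilon$ and $d/2$ about $\sigma(\tau)$. In the second part the same holds for the open edges on its left. Apply (R1). ∎

We need Theorem A for rough domains. This extension is standard, and the argument is recalled in the Appendix.

**Proposition 2.2.** *Let $\Omega^\delta\ni0$ be uniformly bounded Dobrushin domains. Suppose that their Riemann maps $f^\delta:\mathbb D\to\Omega^\delta$ converge locally uniformly to a univalent map, and that the preimages of the marked points have distinct limits. Then $(f^\delta)^{-1}(\gamma)$ converges in law to chordal SLE$_6$, together with its driving term.*

### 2.2. The flow

Fix a value of $\Theta(e_a)$, and define $J$ and $G$ in any Dobrushin domain as in Section 1.2. At a medial vertex $v$, let $I(v)$ be the sum of $J$ over incoming edges minus its sum over outgoing edges.

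In a polygon, orient both boundary arcs from $a$ to $b$. Let $T(v)$ be the direction of the tangent at $v$, determined continuously from $\Theta(e_a)$.

**Lemma 2.3.** *At interior vertices, $I(v)=0$. At a boundary vertex on a straight side,*
$$I(v)=\mp i\,\mathbb P_\Omega\{v\in\gamma\}\,e^{2iT(v)/3},$$
*with the upper sign on the free arc.*

*Proof.* For interior $v$, pair the configurations that differ only at the edge through $v$. If $\gamma$ visits $v$, it does so once in one configuration and twice in the other.

Let it first arrive with direction $\Theta$, and let the single visit turn by $s\pi/2$, where $s=\pm1$. In the other configuration it leaves at $\Theta-s\pi/2$, returns at $\Theta+s\pi$, and leaves at $\Theta+s\pi/2$. The last value is forced, since the remaining paths agree and the total turning is deterministic. With $z=e^{is\pi/3}$, the pair contributes a multiple of
$$(1-z)+(1-z^{-1}+z^2-z)=0 .$$

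On the free arc, $\gamma$ arrives at $T-\pi/4$ and leaves at $T+\pi/4$. On the wired arc the order is reversed. These values are deterministic because $\gamma$ is simple. Finally $2\sin(\pi/6)=1$. ∎

## 3. Decay of the defect

**Theorem 3.1.** *In every Dobrushin domain, at every primal vertex $x$,*
$$|G(x)|\le C\big(\delta/\operatorname{dist}(x,\partial\Omega)\big)^{7/20}.$$

### 3.1. Conditioning on the exterior

Take $x=0$. Let $\vartheta$ be the polar angle about $0$, determined continuously along $\gamma$. We regard its initial value as part of the data of $\Omega$. Put
$$Y=\sum_{e\text{ around }0}e^{5i\vartheta(e)/3}\mathbf 1_{e\in\gamma},\qquad G(\Omega)=\mathbb E_\Omega Y,$$
where $\vartheta(e)$ is evaluated at the midpoint of $e$.

The difference $\Theta(e)-\vartheta(e)$ depends neither on $e$ nor on the path. To see this, continue $\gamma$ from the midpoint of $e$ straight to $0$. All simple arcs from $e_a$ to $0$ are isotopic in $\Omega$, and an isotopy changes the final direction and the final polar angle by the same amount. Hence $|G(\Omega)|=|G(0)|$.

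Two properties are exact.

- $G(\Omega)$ is a martingale under exploration from either end, as long as the exploration stays away from $0$.
- Rotating $\Omega$ by $\pi/2$ and adding $\pi/2$ to $\vartheta$ multiplies $G(\Omega)$ by $e^{5\pi i/6}$.

In lattice units, define
$$M(r)=\sup\big|\mathbb E_\Omega[\,Y\mid\text{edges outside }B(0,r)]\big|.$$
The supremum is over all Dobrushin domains containing $B(0,r+2)$ and all exterior configurations. The function $M$ is nonincreasing and at most $4$.

For a constant $K_0$ to be chosen, let $\widehat M(R)$ be the supremum of $|G(\Omega)|$ over Dobrushin domains with $B(0,R/2)\subset\Omega\subset B(0,2K_0R)$.

**Lemma 3.2.** *With $C$ independent of $K_0$, for $R\ge10K_0$,*
$$M(R)\le CK_0^{-1}M(R/K_0)+\widehat M(R/K_0).$$

*Proof.* Fix the exterior of $B(0,R)$. Explore all interfaces inward from its boundary, each until it returns or reaches $B(0,R/K_0)$.

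If none reaches the smaller ball, then $Y=0$. At least four reach it with probability at most $C/K_0$, and then we use the bound $M(R/K_0)$.

Otherwise exactly two reach it, one incoming and one outgoing. The unexplored component of $0$ is then a Dobrushin domain $\Omega'$, bounded by an open face and a dual face as in [GPS]. The revealed edges determine whether $\gamma$ enters $\Omega'$, and with which polar angle. After leaving $\Omega'$ it cannot return. So the conditional expectation of $Y$ is $0$ or $G(\Omega')$. ∎

For the next two lemmas we use mesh $\delta\to0$ and write $M=M(1/\delta)$. Thus $M$ bounds the conditional expectation of $Y$ given the exterior of any ball $B(0,\rho)$, $\rho\ge1$, lying well inside the domain.

A *triple* $\xi=(f,\alpha,\beta)$ consists of a univalent function $f$ on $\mathbb D$, with $f(0)=0$ and $f'(0)>0$, and real numbers $\alpha<\beta<\alpha+2\pi$. Its marked points correspond to $e^{i\alpha}$ and $e^{i\beta}$. The polar angle of $f(w)$ is $\arg w+\operatorname{Im}\log(f(w)/w)$, where the logarithm is real at $0$ and $\arg w=\alpha$ at the starting point.

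Every Dobrushin domain has a triple, and $\Omega^\delta\to\xi$ means convergence of triples. We write $\theta=\beta-\alpha$ and
$$\mathcal R_t\xi=(e^{it}f(e^{-it}\cdot),\alpha+t,\beta+t).$$

### 3.2. Comparing nearby domains

**Lemma 3.3.** *Let $K\ge10$, and let $\xi=(f,\alpha,\beta)$ and $\tilde\xi=(\tilde f,\alpha,\beta)$ satisfy $f'(0)=\tilde f'(0)=8K$. Let $\eta\le1/100$. Suppose that $h=\tilde f^{-1}\circ f$ is defined on $(1-\eta)\mathbb D$ and that $|h(w)-w|\le\eta$ there. If $\Omega^\delta\to\xi$ and $\tilde\Omega^\delta\to\tilde\xi$ are uniformly bounded, then*
$$|G(\Omega^\delta)-G(\tilde\Omega^\delta)|\le\Big(\frac CK+C\min\{1,\lambda\}+o(1)\Big)M,\qquad \lambda=\frac{K\eta\log(1/\eta)}{\sin(\theta/2)}.$$

*Proof.* We may assume that $\lambda$ is small.

*A common core.* Let $Q=f((1-10\eta)\mathbb D)$, marked at the images of $(1-10\eta)e^{i\alpha}$ and $(1-10\eta)e^{i\beta}$. By Koebe's theorem it contains $B(0,3K/2)$. In the disk coordinate of either limit domain, $Q$ is a star-shaped Jordan domain whose boundary is within $11\eta$ of the unit circle.

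In each coordinate, join the marked points of $Q$ to $e^{i\alpha}$ and $e^{i\beta}$ by disjoint arcs of diameter $O(\eta)$ outside $Q$. This divides the complement of $Q$ into a sector along the wired arc and a sector along the free arc.

Approximate $Q$ and these arcs on the lattice. Starting from $\Omega^\delta$, first force open all edges of the wired sector, and then force closed all edges of the free sector. Each stage gives the interface of a Dobrushin domain, and the last domain is $Q^\delta$. Do the same from $\tilde\Omega^\delta$. The two constructions give $Q^\delta$ the same initial polar angle, since $h(w)/w$ is close to $1$. It therefore suffices to estimate each of these four monotone changes.

*One monotone change.* Let $\gamma$ and $\gamma'$ be the interfaces before and after edges are forced open. The other case is dual. Fix $\rho\in[1,2]$ and put $B=B(0,\rho)$. Let $V$ and $V'$ be the conditional expectations of $Y$ given the edges outside $B$. Both are bounded by $M$, and both vanish if neither curve meets $B$.

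Suppose that both curves meet $B$ and that the annulus of radii $\rho,K$ has only two strands. Then both enter along the same strand. Whatever the configuration in $B$, they follow the same route until they leave along the other strand, and they do not return.

They also enter with the same polar angle. Indeed, the right side of $\gamma'$ contains a dual path from the free arc to $B$. This path is dual-open in both configurations, so neither curve crosses it. Removing it and $B$ leaves a simply connected domain. Hence $V=V'$.

Let $\mathsf L_\rho$ and $\mathsf R_\rho$ be the events that $B$ lies strictly to the left and strictly to the right of the interface. The first is increasing and the second decreasing. If exactly one curve meets $B$, then one of these events has changed. By (R2), the change in $G$ is at most
$$2M\Big(\frac CK+|\mathbb P(\mathsf L_\rho)-\mathbb P'(\mathsf L_\rho)|+|\mathbb P(\mathsf R_\rho)-\mathbb P'(\mathsf R_\rho)|\Big). \tag{3.1}$$

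*Choosing the radius.* In a disk coordinate, each of the five limit domains lies between $(1-11\eta)\mathbb D$ and $\mathbb D$. Its normalized Riemann map $F$ thus satisfies $-C\eta\le\log|F(w)/w|\le0$. Estimating the conjugate function shows that $F$ is within $C\eta$ of the identity on $\frac12\mathbb D$. It also shows that the preimages of the marked points are within $C\eta\log(1/\eta)$ of $e^{i\alpha}$ and $e^{i\beta}$.

An automorphism of $\mathbb D$ that moves points by at most $C\lambda/K$ corrects the marked points. So the first limit domain can be mapped conformally onto each of the others, respecting the marked points and moving points of $B(0,3)$ by at most $C\lambda$.

Let $\ell(\rho)$ and $r(\rho)$ be the SLE$_6$ probabilities of $\mathsf L_\rho$ and $\mathsf R_\rho$ in the first limit domain. By Proposition 2.2, in all five domains the limit points of $\mathbb P(\mathsf L_\rho)$ lie between $\ell(\rho+C\lambda)$ and $\ell(\rho-C\lambda)$. The same holds for $\mathsf R_\rho$ and $r$.

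The functions $\ell$ and $r$ are nonincreasing and bounded by $1$. Hence there is $\rho\in[1,2]$ at which both of these intervals have length $O(\lambda)$. Use this $\rho$ in (3.1). ∎

### 3.3. Exploring from both ends

**Lemma 3.4.** *There is an absolute constant $C$ such that, for each $K_0$ and each large $L$,*
$$\widehat M(Lr)\le CL^{-3/8}M(r)\qquad\text{for all } r\ge r_0(K_0,L).$$

*Proof.* Rescale so that $\delta=1/r$, and take any sequence of domains allowed in $\widehat M(Lr)$. Pass to a subsequence along which the triples converge, with limiting map $f_0$. Then $f_0'(0)\ge L/2$.

If $\theta$ is within $\varepsilon$ of $0$ or $2\pi$, then (R3) shows that $\gamma$ meets $B(0,1)$ with probability $O(\varepsilon^c)$. In that case
$$|G|\le C\varepsilon^cM. \tag{3.2}$$
So we may assume that the limit is nondegenerate. Put
$$K=L^{1/6},\qquad T=\log\frac{f_0'(0)}{8K},\qquad s=\tfrac1{12}\log L .$$

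*The limiting exploration.* Measure time by the decrease of the logarithm of the conformal radius at $0$. Explore from $a$ and from $b$ in turn, on consecutive time intervals of length $1/m$, until time $T$. Put $\varsigma(t)=1$ while exploring from $a$, and $\varsigma(t)=-1$ otherwise.

Chordal and radial SLE$_6$ agree until disconnection [LSW1]. By Proposition 2.2, as $\delta\to0$ the exploring angle becomes a Brownian motion of speed $6$, and the other angle follows the radial Loewner flow. With $\zeta=(\alpha+\beta)/2$, this says that
$$d\theta=\cot(\theta/2)\,dt+\sqrt6\,dB,\qquad d\zeta=\tfrac12\varsigma(t)\big(\cot(\theta/2)\,dt-\sqrt6\,dB\big),$$
until $\theta$ hits $0$ or $2\pi$. Let $\mathcal S$ be the event that this has not happened by time $T$. By (3.2), the complement of $\mathcal S$ contributes $o(M)$ to $G(\Omega^\delta)$.

Now let $m\to\infty$. The law of $\theta$ does not depend on $m$. On $\mathcal S$, the integral $\int\varsigma\cot(\theta/2)\,dt$ tends to zero. The Brownian motion $\int\varsigma\,dB$ becomes independent of $B$, because their covariation $\int\varsigma\,dt$ tends to zero. In the limit,
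$$\zeta_t=\zeta_0+\sqrt{3/2}\,B'_t,\qquad B'\text{ a Brownian motion independent of }\theta. \tag{3.3}$$
The maps converge to the Loewner chain $(f_t)$, started from $f_0$, with driving measure $\frac12(\delta_{e^{i\alpha_t}}+\delta_{e^{i\beta_t}})$.

Choose $m=m(\delta)\to\infty$ slowly and use Skorokhod's representation. We obtain
$$G(\Omega^\delta)=\mathbb E[G(\Omega_T^\delta);\mathcal S]+o(M), \tag{3.4}$$
where $\Omega^\delta_T\to\xi_T=(f_T,\alpha_T,\beta_T)$ almost surely on $\mathcal S$.

The generator $3\partial_\theta^2+\cot(\theta/2)\partial_\theta$ has the positive eigenfunction $\sin^{1/3}(\theta/2)$, with eigenvalue $-1/4$. The corresponding Doob transform is a radial Bessel process. After time $1$ its transition density is bounded by a multiple of its invariant density $\sin^{4/3}(\theta/2)$; see [La]. Therefore
$$\mathbb P\{\mathcal S,\ \theta_T\in d\theta\}\le Ce^{-T/4}d\theta\le CL^{-5/24}d\theta. \tag{3.5}$$

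*Forgetting the initial shape.* Write $f_T=f_s\circ F$. The map $F:\mathbb D\to\mathbb D$ depends only on the driving measure after time $s$, and
$$\mu:=F'(0)=e^{-(T-s)}\le CL^{-3/4}.$$
Define $\tilde\xi_T=(f_s'(0)F,\alpha_T,\beta_T)$. We claim that Lemma 3.3 applies to $\xi_T$ and $\tilde\xi_T$ with $\eta=C_1\mu^{1/2}$, for a large absolute constant $C_1$.

Put $k=f_s/f_s'(0)$, so that $h=F^{-1}\circ k\circ F$ and $|k(z)-z|\le C|z|^2$ for $|z|\le1/2$. Let $|w|\le1-\eta$. The growth theorem gives $|F(w)|\le\mu/\eta^2\le1/2$.

The function $g(z)=\mu/F(1/z)$ belongs to the class $\Sigma$, so it satisfies $|g'(z)|\ge1-|z|^{-2}$; see [Po]. This gives $|F(w)|^2\le\mu|F'(w)|/\eta$. Hence
$$|k(F(w))-F(w)|\le C\mu|F'(w)|/\eta<\eta|F'(w)|/4 .$$
By Koebe's theorem $k(F(w))\in F(B(w,\eta))$, which proves the claim.

For each triple $\xi$, choose lattice approximations $\xi^\delta\to\xi$ in a measurable way that commutes with $\mathcal R_{\pi/2}$. We have $K\eta\le CL^{-5/24}$. Lemma 3.3, (3.5) and Fatou's lemma give
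$$\big|\mathbb E[G(\Omega^\delta_T)-G(\tilde\xi_T^\delta);\mathcal S]\big|\le CL^{-5/24}\big(L^{-1/6}+L^{-5/24}\log^2L\big)M+o(M). \tag{3.6}$$

*Cancellation.* The number $f_s'(0)$ is deterministic. By (3.3), $\tilde\xi_T=\mathcal R_{\zeta_s}\xi'$, where $(\xi',\mathbf 1_{\mathcal S})$ is independent of $\zeta_s$. Set
$$H(t)=\mathbb E[G((\mathcal R_t\xi')^\delta);\mathcal S].$$
Then $|H|\le M\,\mathbb P(\mathcal S)$ and $H(t+\pi/2)=e^{5\pi i/6}H(t)$. So $H$ contains only the frequencies $5/3+4j$, $j\in\mathbb Z$. Since $\zeta_s$ is Gaussian with variance $3s/2$,
$$|\mathbb EH(\zeta_s)|\le M\,\mathbb P(\mathcal S)\sum_je^{-\frac34(5/3+4j)^2s}\le CL^{-5/24}L^{-25/144}M. \tag{3.7}$$

Together, (3.4), (3.6) and (3.7) give $|G(\Omega^\delta)|\le(CL^{-3/8}+o(1))M$. The sequence of domains was arbitrary, so the lemma follows. ∎

*Proof of Theorem 3.1.* For large $R$, Lemmas 3.2 and 3.4 give
$$M(R)\le CK_0^{-1}M(R/K_0)+CL^{-3/8}M(R/(K_0L)).$$
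Let $\chi=7/20<3/8$. Choose $K_0$ with $CK_0^{\chi-1}\le1/2$, and then $L$ with $CK_0^\chi L^{\chi-3/8}\le1/2$. By induction, $R^\chi M(R)$ is bounded. ∎

## 4. The boundary one-point function

Fix a conformal map $\varphi:D\to\mathbb H$ with $\varphi(a)=0$ and $\varphi(b)=\infty$, and let $N$ be large. An initial segment of the interface is *admissible* if its image lies in $B(0,N)$.

For such a segment, let $\Omega$ be the slit domain, $g$ the Loewner map of the image, and $W$ the current value of the driving term. Put $\varphi_\Omega=g\circ\varphi-W$. We identify a boundary medial vertex $v$ with the nearest boundary point.

**Proposition 4.1.** *There are numbers $q_\delta$, bounded away from $0$ and $\infty$, with the following property. For every admissible segment, and every $1$-Lipschitz function $k$ with $|k|\le1$ supported in $\{N^3\le|x|\le2N^3\}$,*
$$\frac{\delta}{p_\delta}\sum_vk(\varphi(v))\,|\varphi'(v)|^{2/3}\,\mathbb P_\Omega\{v\in\gamma\}=q_\delta\int k(x)\Big|\frac{g'(x)}{g(x)-W}\Big|^{1/3}dx+O(N^C\delta^c).$$

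### 4.1. Polygons

Let $A$ be larger than a suitable power of $N$, and smaller than a small power of $1/\delta$. Take a rectangular grid made of lattice lines, which includes the sides of $D$ and has spacings between $1/A$ and $2/A$.

Let $P\subset D$ be a simply connected union of grid cells with $\varphi(D\setminus P)\subset B(0,2N)$. Mark $b$ and a boundary point $a'$ with $|\varphi(a')|\le 2N$. Let $\varphi_P:P\to\mathbb H$ be the conformal map with $\varphi_P(a')=0$ and $\varphi_P/\varphi\to1$ at $b$.

Write $r(z)$ for the distance from $z$ to the corners and marked points of $P$. Define a measure on $\mathbb R$ by
$$\nu_P=\frac\delta{p_\delta}\sum_{v:\,r(v)\ge10\delta}\mathbb P_P\{v\in\gamma\}\,|\varphi_P'(v)|^{2/3}|\varphi_P(v)|^{1/3}\,\delta_{\varphi_P(v)},$$
where $v$ runs over boundary medial vertices. Put $q_P=\frac1\pi\int(1+y^2)^{-1}d\nu_P(y)$.

**Lemma 4.2.** *Let $2\le\Lambda\le A/2$. If $k$ is supported in $[-\Lambda,\Lambda]$ and has Lipschitz constant at most $\Lambda^C$, then*
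$$\int k\,d\nu_P=q_P\int k\,dy+O\big(\Lambda^C(A^{-1/2}q_P+A^C\delta^{1/120})\big).$$

*Proof.* Fix $w$ with $|w|\le A$ and $\operatorname{Im}w\ge1/A$. Use the test function
$$\psi=(\varphi_P')^{2/3}\,\varphi_P^{1/3}\,(\varphi_P-\bar w)^{-2}.$$

*Size of $\psi$.* The function $U=1/(\varphi_P-\bar w)$ is univalent and bounded by $A$, and $|\psi|\le A^C|U'|^{2/3}$. By Schwarz reflection, $U$ extends univalently to a disk of radius $A^{-C}r(z)$ about any $z\in\overline P$, and $\psi$ extends holomorphically. The estimates of Beurling and Koebe give $|U'|\le A^Cr^{-1/2}$. By Cauchy's formula,
$$|\psi^{(j)}(z)|\le A^Cr(z)^{-1/3-j},\qquad j=0,1,2. \tag{4.1}$$

*Summation by parts.* Replace $\psi$ by $0$ at vertices with $r<10\delta$. Then
$$\sum_v\psi(v)I(v)=\sum_eJ(e)\big(\psi(e^+)-\psi(e^-)\big), \tag{4.2}$$
where $e^-$ and $e^+$ are the tail and head of $e$.

Each medial edge $e$ lies around exactly one primal vertex $x$. Away from the cutoff,
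$$\psi(e^+)-\psi(e^-)=2^{-1/2}\delta\,e^{i\Theta(e)}\psi'(x)+O(\delta^2A^Cr(x)^{-7/3}).$$
By (4.1) and $|J|\le1$, these Taylor errors sum to $O(A^C\delta^{-1/3})$. So do the cutoff terms and the terms within $O(\delta)$ of the boundary.

The remaining terms give $2^{-1/2}\delta\sum_x\psi'(x)G(x)$. By Theorem 3.1, this is bounded by
$$A^C\delta^{-13/20}\int_Pr(z)^{-4/3}\operatorname{dist}(z,\partial P)^{-7/20}d^2z\le A^C\delta^{-13/20}.$$
The integral converges at the corners because $4/3+7/20<2$.

*Boundary phases.* By Lemma 2.3, only boundary vertices contribute to the left side of (4.2). Moving them onto $\partial P$ costs $O(A^C\delta^{-1/3})$.

Up to a common constant, $\arg\varphi_P'=-T$ on the free arc, where $\varphi_P>0$, and $\arg\varphi_P'=\pi-T$ on the wired arc, where $\varphi_P<0$. On the wired arc, the product $(\varphi_P')^{2/3}\varphi_P^{1/3}e^{2iT/3}$ therefore carries the extra phase $e^{2\pi i/3}e^{\pi i/3}=-1$. This cancels the change of sign in Lemma 2.3.

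Multiply (4.2) by $\delta/p_\delta$ and use (2.1). Since $7/20-1/3=1/60$, we get
$$\Big|\int(y-\bar w)^{-2}d\nu_P(y)\Big|\le A^C\delta^{1/120}.$$

*Conclusion.* Up to a constant factor, the left side is the modulus of the gradient of the Poisson integral of $\nu_P$ at $w$. That Poisson integral equals $q_P$ at $i$. It is therefore $q_P+O(A^C\delta^{1/120})$ at $x+i/A$ for $|x|\le\Lambda$.

Integrate this against $k(x)$. The result is the $\nu_P$-integral of the Poisson smoothing of $k$ at height $1/A$. This smoothing differs from $k(y)$ by at most $\Lambda^CA^{-1/2}/(1+y^2)$, and the lemma follows. ∎

### 4.2. Slit domains

*Proof of Proposition 4.1.* We choose $A$ and $\Lambda$ as small powers of $1/\delta$, with $\Lambda$ a sufficiently small power of $A$. We may assume that $N$ is at most a sufficiently small power of $\Lambda$, since otherwise the statement is trivial. Call the set of boundary vertices with $N^3\le|\varphi(v)|\le\Lambda/2$ the *window*.

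*Step 1: an approximating polygon.* Remove from $D$ the closed grid cells that meet the slit, and let $P$ be the component adjacent to $b$. Each new boundary point is joined to $\partial\Omega$, outside $P$, by a path of diameter at most $C/A$.

By Beurling's estimate, the hull $\varphi_\Omega(\Omega\setminus P)$ has height at most $N^CA^{-1/2}$, and its width is $O(N)$. The map that removes it thus moves points by at most $N^CA^{-c}$. We can therefore choose $a'$ so that
$$|\varphi_P-\varphi_\Omega|\le N^CA^{-c}\quad\text{on }\overline P. \tag{4.3}$$
By reflection, the derivatives also agree in the window, up to a relative error of the same form.

*Step 2: comparing the visit probabilities.* We claim that in the window
$$|\mathbb P_\Omega\{v\in\gamma\}-\mathbb P_P\{v\in\gamma\}|\le\Lambda^CA^{-c}p_\delta. \tag{4.4}$$
By duality, take $v$ on the free arc. Then $v\in\gamma$ exactly when the adjacent primal vertex is connected to the wired arc.

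Let $\sigma$ trace the boundary of the cluster of that vertex, starting at $v$ in the direction of $b$. Let $\Gamma$ be the boundary arc from $v$ through the starting point of $\gamma$ to $b$. The connection occurs exactly when $\sigma$ first touches $\Gamma$ on its wired part.

Use the same configuration in $P$ and in $\Omega$. The two explorations agree until the first contact in $P$. Their outcomes can differ only if $\sigma$ first leaves the half-disk of radius $r_v=|v-b|/2$ about $v$. That has probability at most $Cp_\delta(r_v)\le\Lambda^Cp_\delta$.

Given the exploration up to its first contact in $P$, Lemma 2.1 shows that it touches $\Gamma$ in $\Omega$ within distance $A^{-1/2}$, except with probability $O(A^{-c})$. By Beurling's estimate and (4.3), the two contact points then have images within $\lambda=N^CA^{-c}$ of each other.

They lie on arcs of the same type unless $\sigma$ reaches $\varphi_\Omega^{-1}(B(0,3\lambda))$. That requires an open crossing of the half-disk and, independently, an open crossing of $\varphi_\Omega^{-1}\{3\lambda<|w|<1\}$. Now (R3) proves (4.4).

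*Step 3: a constant depending on the domain.* Define $\nu_\Omega$ in the window by the same formula as $\nu_P$. In the window, $\mathbb P_P\{v\in\gamma\}\le Cp_\delta(r_v)$. Applying Lemma 4.2 to one test function at scale $N^3$ gives $q_P\le N^C$.

Write $q_\Omega=q_P$. Lemma 4.2, (4.3) and (4.4) now yield
$$\int k\,d\nu_\Omega=q_\Omega\int k\,dy+O(\delta^c) \tag{4.5}$$
for $k$ supported in the image of the window, with Lipschitz constant at most $\Lambda^C$.

This holds in particular for the empty slit, with $P=D$, and we set $q_\delta=q_D$. On a fixed boundary segment away from the corners and marked points, RSW gives $\mathbb P_D\{v\in\gamma\}\asymp p_\delta$. Lemma 4.2 then shows that $q_\delta\asymp1$.

*Step 4: the constant does not depend on the domain.* Take $v$ with $|\varphi(v)|\asymp\Lambda$, so that $r_v\le C\Lambda^{-c}$. The domains $\Omega$ and $D$ agree within distance $N^{-C}$ of $b$.

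In the natural coupling, the events $\{v\in\gamma\}$ differ only if an arm runs from $v$ to that distance. By independence and (R1), this has probability at most $p_\delta(r_v)N^C\Lambda^{-c}$. By RSW, $\mathbb P_D\{v\in\gamma\}\ge cp_\delta(r_v)$.

So the two visit probabilities have ratio $1+O(N^C\Lambda^{-c})$. The same is true of $\varphi_\Omega$ and $\varphi$, and of their derivatives. Apply (4.5) in both domains to a nonnegative test function at scale $\Lambda$. This gives
$$q_\Omega=q_\delta+O(N^C\delta^c).$$

Finally, apply (4.5) to the function $y\mapsto k(x)\,g'(x)^{-2/3}|y|^{-1/3}$, where $y=g(x)-W$. Changing variables from $y$ to $x$ gives the proposition. ∎

## 5. Convergence rate for the path

Extend $\gamma^\delta$ by short segments to $a$ and $b$. Let $W^\delta$ be the driving term of $\varphi(\gamma^\delta)$, parameterized by half-plane capacity. Throughout this section, $N$ is a sufficiently small power of $1/\delta$.

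### 5.1. The driving term

**Proposition 5.1.** *There is a coupling with a standard Brownian motion $B$ such that*
$$\mathbb P\Big\{\sup_{t\le N}|W^\delta_t-\sqrt6B_t|>N^C\delta^c\Big\}\le N^C\delta^c .$$

*Proof.* Let $\eta=\delta^{c_0/3}$, where $c_0\le1/2$ is an exponent for which Proposition 4.1 holds. Divide the exploration into stages. A stage ends at the first lattice step at which time has increased by $\eta^2$ or the driving term has moved by $\eta$.

Stop after the stage in which $t\ge N$ or $|W^\delta|\ge N/100$. All segments considered are then admissible. By Beurling's estimate, the increments in one stage satisfy $\Delta t\le2\eta^2$ and $|\Delta W|\le2\eta$.

For fixed $k$, the left side in Proposition 4.1 is a martingale. Put $X=g_t(x)-W_t^\delta$ and $m=|g_t'(x)/X|^{1/3}$. The Loewner equation gives
$$\frac{\Delta m}{m}=\frac{\Delta W}{3X}+\frac{2\,((\Delta W)^2-6\Delta t)}{9X^2}+O(\eta^3).$$

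Use one nonnegative bump function $k$ on each half-axis. This gives two linear equations for the conditional means of $\Delta W$ and $(\Delta W)^2-6\Delta t$. The first coefficient changes sign between the equations and the second does not. So the inverse of the system has norm at most $N^C$, and
$$|\mathbb E[\Delta W\mid\mathcal F]|+|\mathbb E[(\Delta W)^2-6\Delta t\mid\mathcal F]|\le N^C\eta^3, \tag{5.1}$$
where $\mathcal F$ is the past at the start of the stage.

We conclude by the Skorokhod embedding argument of [LSW2, BJK]. Since $\Delta t+(\Delta W)^2\ge\eta^2$, (5.1) gives $\mathbb E[\Delta t\mid\mathcal F]\ge c\eta^2$. Thus at most $CN\eta^{-2}$ stages are needed, outside an event of probability $O(\eta^c)$.

Embed the centered increments of $W^\delta$ in $\sqrt6B$, at stopping times $u_j$. The total centering correction is at most $N^C\eta$. By (5.1), $\mathbb E[\Delta u-\Delta t\mid\mathcal F]=O(N^C\eta^3)$, and the conditional second moments are $O(\eta^4)$.

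Doob's inequality gives $\max_j|u_j-t_j|\le N^C\eta^{1/2}$, outside an event of probability $N^C\eta$. Here $t_j$ is the capacity after $j$ stages. The modulus of continuity of $B$ now gives the claimed bound up to the stopping time. Finally, $|\sqrt6B|$ reaches $N/200$ by time $2N$ with probability at most $Ce^{-cN}$. ∎

### 5.2. The tip structure modulus

Following [JV], say that $\gamma^\delta$ has a *nested $(r,R)$-bottleneck* if there are a time $t$ and a crosscut $\mathcal C$ of $D\setminus\gamma^\delta[0,t]$ with the following properties. The crosscut has diameter at most $r$ and separates the tip from $b$. The piece of the curve since its last visit to $\overline{\mathcal C}$, or since the start if there is no visit, has diameter at least $R$.

**Lemma 5.2.** *For $r\ge\delta$ and $R\le1$, a nested $(r,R)$-bottleneck with $\operatorname{dist}(\mathcal C,b)\ge R$ occurs with probability at most $Cr^cR^{-C}$.*

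*Proof.* Put $r_1=r^\epsilon$, for a small absolute $\epsilon>0$, and $r_2=r_1^{1/4}$. We may assume that $r_2\le R/100$.

If $\gamma^\delta[0,t]$ did not meet $\overline{\mathcal C}$, it would lie in a piece of $D$ of diameter $O(r)$, which is impossible. So the curve visits $\overline{\mathcal C}$, moves a distance at least $R/3$, returns to $\mathcal C$, and then leaves for $b$. There are three cases.

*The crosscut is at distance at least $r_1$ from $\partial D$.* Its endpoints are then $\gamma^\delta(s_1)$ and $\gamma^\delta(s_2)$, with $s_1\le s_2$. The Jordan curve formed by $\mathcal C$ and $\gamma^\delta[s_1,s_2]$ encloses $\gamma^\delta(s_2,t]$, so it has diameter at least $R$.

Consider an annulus of radii $Cr$ and $r_1/2$ about $\mathcal C$. The curve crosses it once before $s_1$, twice during $[s_1,s_2]$, and three times afterward. By (R2) and a union bound, this has probability at most $Cr^{-2}(r/r_1)^{2+c}$. This is $O(r^c)$ if $\epsilon$ is small.

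*The crosscut is within $r_1$ of $\partial D$, but at least $2r_2$ from the corners and from $a$.* Then four strands cross a half-annulus of radii $Cr_1$ and $r_2$, with three alternating arms between them. The probability is at most $Cr_1^{-1}(r_1/r_2)^2=Cr_1^{1/2}$.

*The crosscut is within $2r_2$ of a corner or of $a$.* Then an arm of interior edges crosses an annulus of radii $3r_2$ and $R/4$ about one of finitely many points. Apply (R1). ∎

### 5.3. Proofs of the main results

*Proof of Theorem 1.1.* Use the coupling of Proposition 5.1, and let $\varphi(\gamma)$ be driven by $\sqrt6B$. Scale the half-plane by $N^{-1/2}$, so that the time interval becomes $[0,1]$. With high probability, the rescaled driving terms $W$ and $W^\delta$ are within $\varepsilon=N^C\delta^c$ of each other. Let $f_t$ and $f_t^\delta$ be the inverse Loewner maps, and put $y=\varepsilon^{1/2}$.

We use three estimates from [JV], in their chordal form.

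1. If $\operatorname{Im}z=y$, then $|f_t(z)-f^\delta_t(z)|+y|f_t'(z)-(f_t^\delta)'(z)|\le C\varepsilon/y$ (Section 2.3 there).
2. There are $\beta\in(0,1)$ and $q>0$ such that, with probability at least $1-Cy^q$, we have $d\,|f_t'(W_t+id)|\le Cd^{1-\beta}$ for all $d\le y$ and $t\le1$ (Proposition A.4 there).
3. The tip of the discrete curve is within $C\eta_{\rm tip}(C\Delta)$ of $f_t^\delta(W_t^\delta+iy)$, where $\Delta=y|(f^\delta_t)'(W_t^\delta+iy)|$ (Proposition 3.2 there). Here $\eta_{\rm tip}(r)$ is the larger of $r$ and the supremum of those $R$ for which the image curve has a nested $(r,R)$-bottleneck.

By the first two estimates and Koebe's distortion theorem, $\Delta\le Cy^{1-\beta}$. They also show that the SLE tip is within $Cy^{1-\beta}$ of $f_t^\delta(W_t^\delta+iy)$.

On the region visited, $\varphi$ and its inverse are Hölder continuous, with absolute exponents and constants at most $N^C$. This region is at distance at least $N^{-C}$ from $b$. Lemma 5.2 therefore gives $\eta_{\rm tip}(Cy^{1-\beta})\le N^C\delta^c$, outside an event of probability $N^C\delta^c$.

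Mapping back to $D$, we conclude that the two curves are within $N^C\delta^c$ of each other up to capacity time $N$, outside an event of probability $N^C\delta^c$.

By time $N$, each image curve has reached modulus $c\sqrt N$. So each curve has entered $B(b,N^{-c_1})$, for some $c_1>0$. If $\gamma^\delta$ later leaves $B(b,N^{-c_1/2})$, an arm of interior edges crosses the annulus between these balls. By (R1) this has probability $O(N^{-c})$. The same bound passes to SLE$_6$ by Theorem A.

Hence $\mathbf d(\gamma^\delta,\gamma)\le N^C\delta^c+CN^{-c}$, outside an event whose probability has the same bound. Taking $N$ to be a small enough power of $1/\delta$ proves the theorem. ∎

*Proof of Corollary 1.2.* Take $D=(0,k)\times(0,l)$, $a=0$ and $b=k+il$. Let $\Gamma$ be the union of the top and right sides. Moving a side by one lattice step changes the crossing probability by $O(\delta^c)$, by Lemma 2.1. Up to this error, a crossing occurs exactly when $\gamma^\delta$ first touches $\Gamma$ on the right side. For SLE$_6$, the probability of that event is Cardy's value.

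Consider the piece of $\gamma^\delta$ from its first approach within $\varepsilon$ of $\Gamma$ to its first contact with $\Gamma$. By Lemma 2.1 and (R1), outside an event of probability $O(\varepsilon^c)$ this piece has diameter at most $\varepsilon^{1/2}$ and is at distance at least $10\varepsilon^{1/2}$ from $b$. Letting $\delta\to0$ gives the same statement for SLE$_6$, up to constants.

Take $\varepsilon=2\delta^u$ in the coupling of Theorem 1.1. Outside an event of probability $O(\delta^c)$, the two first contacts are close to each other and far from $b$. They then lie on the same side. ∎

## Appendix. Convergence in rough domains

We recall why Theorem A implies Proposition 2.2. The first step is Cardy's formula for uniformly bounded lattice domains with four marked points that converge in the Carathéodory sense.

Explore from one marked point. The crossing event is decided by which of the two opposite sides is touched first. Replace those two sides by an inner approximation on a grid of spacing $\varepsilon$. As in Step 2 of Section 4.2, Lemma 2.1, Beurling's estimate and (R3) show that the outcome changes with probability $O(\varepsilon^c)$. That step does not use Proposition 2.2.

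Repeat from the opposite marked point to replace the other two sides. After trimming any pinch points, we have one of finitely many Jordan polygons. Its marked points have conformal positions within $O(\varepsilon^c)$ of the original ones. Apply Theorem A, and then let $\varepsilon\to0$.

By RSW and [KS], the conformal images of the interfaces are tight together with their driving terms, and every subsequential limit is a Loewner curve. Cardy's formula in the slit domains supplies the martingale that identifies the driving term as $\sqrt6B$, as in [Sm]; see also [CN]. This proves Proposition 2.2. ∎
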